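\documentclass[a4paper,11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\let\geq\geqslant
\let\leq\leqslant
\DeclareMathOperator{\tin}{in}
\DeclareMathOperator{\tout}{out}

\title{An Almost Linear-Time Algorithm for Computing\\ Weighted Straight Skeletons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the straight skeleton of an $n$-vertex polygon with arbitrary
positive edge weights can be computed in
$n\,2^{O(\log^{2/3}n)}=n^{1+o(1)}$ expected time. The polygon may have
holes, it may be degenerate, and its coordinates may be arbitrary real
numbers. Earlier algorithms for this problem take $\omega(n^{3/2})$ time
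in the worst case, and the reduction to motorcycle graphs that is used for
unweighted skeletons does not apply to it.

This result follows from a general theorem on collision detection. Suppose
that $n$ moving semi-algebraic objects are created and destroyed online in
the plane, and that they sweep disjoint regions. Then each of their
collisions can be reported as it happens, within the same total time
bound. In particular, this bound holds for motorcycle graphs with curved
tracks. We also show that, when weights of both signs are allowed, the
weighted straight skeleton is at least as hard as Hopcroft's problem with
integer coordinates.
\end{abstract}

\section{Introduction}

Let $P$ be a polygon in which every edge has a positive weight. Translate
each edge toward the interior, at a speed equal to its weight. The boundary
becomes a \emph{wavefront} that loses edges, breaks into pieces, and
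eventually vanishes. The graph drawn by the vertices of this wavefront is
the \emph{weighted straight skeleton} of $P$. It is the plan of a roof over
$P$ whose faces have prescribed slopes. The case of equal weights is the
straight skeleton of Aichholzer et al.~\cite{AAAG}. The weighted version
was considered by Eppstein and Erickson~\cite{EE}, and its structure was
studied by Biedl et al.~\cite{Biedl}. It is used for modeling roofs and
terrains~\cite{HP,KW}, for decomposing convex polygons~\cite{Aur}, and for
constructing straight skeletons of polyhedra~\cite{BEGV}.

The skeleton has linear size, but it has proved difficult to compute.
A reflex vertex may run into a distant edge, and each such collision
changes the motions that determine the later ones. Eppstein and
Erickson~\cite{EE} obtained a subquadratic algorithm by range searching.
Subsequent progress on unweighted skeletons relied on their
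\emph{motorcycle graph}, in which points move along lines and stop when
they hit the track of another point. The unweighted skeleton can be
recovered from such a graph in near-linear time~\cite{Bowers,CMV},
following a characterization by Cheng and Vigneron~\cite{CV} and Huber and
Held~\cite{HH}. Vigneron and Yan~\cite{VY} showed how to compute motorcycle
graphs in $O(n^{4/3+\eps})$ time. As Cheng, Mencel and Vigneron point
out~\cite{CMV}, this characterization fails in the presence of weights, so
the weighted problem did not benefit from these advances.

In this paper, we compute weighted straight skeletons in almost linear
time. We do not use motorcycle graphs. We simulate the wavefront in
chronological order, and the only property that we need is that no point of
the plane is swept twice.

The idea is the following. When the process is over, any $m$ features
(vertices and edges) of the wavefront have swept disjoint regions. So the
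plane can be cut into roughly $r$ \emph{zones}, each meeting $m/r$ of these
regions. If we knew these zones at the start, we could split collision
detection into roughly $r$ subproblems of size $m/r$. But they depend on
the outcome of the process, and our algorithm never finds them. Instead, it
groups all conceivable zones into $r^{O(1)}$ \emph{classes}, such that the
features would enter any two zones of a class in nearly the same order.
Each class keeps a \emph{container} that holds the first $O(m/r)$ surviving
features in this order. Another feature is safe from everything outside the
container as long as it stays in a zone of this class that only objects of
the container have reached. Choosing a few classes, and assigning the
features to them, is an online facility location problem, which can be
solved within a polylogarithmic factor of the best choice in hindsight. The
unknown zones appear only in the analysis, where they show that this best
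choice is cheap.

\subsection{Our results and comparison with previous work}

All our algorithms are Las Vegas algorithms. Their time bounds do not
depend on the precision of the input.

\paragraph{Collision detection.}
Our main tool is a data structure that maintains a set of moving and
deforming objects in the plane under insertions and deletions, and that
advances a clock to the next collision. The objects are semi-algebraic and
have constant complexity. If the regions that they sweep turn out to be
disjoint, in a sense made precise in Section~\ref{sec:notation}, then the
total expected time for $n$ objects is $n\,2^{O(\log^{2/3}n)}$
(Theorem~\ref{th:main}). Nothing is assumed about the motion that an object
would have had after its deletion, and deletion times are not known in
advance.

The closest earlier result that we know of is due to Ishaque, Speckmann and
T\'oth~\cite{IST}. They shoot rays among disjoint polygons in near-linear
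total time, provided that each ray becomes an obstacle for the later ones.
They also exploit the planarity of the final picture, but their rays are
straight and are drawn one after another. Our objects move simultaneously.

\paragraph{Weighted straight skeletons.}
We compute the straight skeleton of a polygon with holes and positive
weights in $n\,2^{O(\log^{2/3}n)}$ expected time, including in degenerate
cases (Theorem~\ref{th:skeleton}). This is optimal up to a factor
$n^{o(1)}$. To our knowledge, the only earlier subquadratic method is that
of Eppstein and Erickson~\cite{EE}, from 1998. It takes $O(n^{8/5+\eps})$
time. (Their $O(n^{17/11+\eps})$ bound for unweighted skeletons is
sometimes quoted for the weighted case too.) Near-linear algorithms were
known for convex polygons~\cite{Biedl} and for monotone
polygons~\cite{BiedlMono}.

The sign of the weights matters. If edges may also move outward, then
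finding just the first event is as hard as detecting an incidence between
$n$ points and $n$ lines with integer coordinates
(Proposition~\ref{prop:signs}). This is Hopcroft's problem. It can be solved
in $O(n^{4/3})$ time~\cite{CZ}, no smaller exponent is known, and there is
an $\Omega(n^{4/3})$ lower bound in a restricted model~\cite{Er96}.

\paragraph{Motorcycle graphs.}
The $O(n^{4/3+\eps})$-time algorithms of Vigneron and Yan~\cite{VY} and
Mamano et al.~\cite{Mamano} are based on ray shooting, and they assume
straight tracks. Our bound holds for motorcycles that follow algebraic
curves at varying speeds, and that may be launched during the simulation
(Corollary~\ref{cor:curved}).

\paragraph{Techniques and limitations.}
We combine several known ideas. Zones are obtained by random
sampling~\cite{Clarkson,HW}. Cheng and Vigneron~\cite{CV} already simulated
motorcycles within a cutting; theirs is a cutting of the supporting lines,
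which can be computed beforehand, but has $r^2$ cells rather than roughly
$r$. Our containers are a kinetic analogue of the halfspace containers of
Braverman et al.~\cite{BKMS}. The facility location algorithm is adapted
from Alon et al.~\cite{Alon}, and insertions are handled by periodic
rebuilding, in the spirit of Bentley and Saxe~\cite{BS}. What we believe to
be new is the use of a competitive online algorithm to perform divide and
conquer with respect to a cutting that is never known.

The constants in our bounds are far too large for the algorithm to be
practical. We do not obtain a deterministic algorithm, nor a
polylogarithmic overhead.

\subsection{Notation and preliminaries}\label{sec:notation}

We work in the real-RAM model, with random numbers and with roots of
polynomials of constant degree. A subset of $\R^d$, where $d=O(1)$, is
\emph{elementary} if it is defined by a first-order formula of constant
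size over the reals, with arbitrary real parameters. By quantifier
elimination, these are the semi-algebraic sets of constant description
complexity, and a constant-size statement about $O(1)$ of them can be
decided in constant time~\cite{BPR}. We identify an elementary set with its
vector of parameters. We will use two standard facts.
\begin{itemize}
\item \emph{Cylindrical decomposition}~\cite{BPR,Collins}. Given $N$
elementary sets in $\R^d$, we can compute in $N^{O(1)}$ time a partition of
$\R^d$ into connected elementary \emph{cells}, and a point in each cell,
such that each given set is a union of cells. The first axis is partitioned
into points and open intervals, and each cell projects onto one of them.
When $d=2$, a cell is the graph of a continuous function over its
projection, or the open band between two such graphs (possibly at
infinity).
\item \emph{$\eps$-nets}~\cite{Clarkson,HW}. Let $X$ be a set of $O(n)$
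points in $\R^d$, and fix $O(1)$ formulas. With probability at least
$1-n^{-6}$, a random sample of $O(\eps^{-1}\log n)$ points of $X$ meets
every set that is defined by one of these formulas, with any parameters,
and that contains more than $\eps|X|$ points of $X$.
\end{itemize}

An \emph{object} $a$ is an elementary subset of $\R^2\times\R$. Its
position at time $t$ is $a(t)=\{p \mid (p,t)\in a\}$. It is inserted at a
time $\tin(a)$ and deleted at a time $\tout(a)$, and we require that
$a(t)=\emptyset$ for $t\leq\tin(a)$. If it is never deleted, $\tout(a)$ is
the final time of the simulation. The object is \emph{alive} at time $t$ if
$\tin(a)<t\leq\tout(a)$. Two distinct objects \emph{collide} at time $t$ if
they are alive and $a(t)\cap b(t)\neq\emptyset$. The \emph{trace} of $a$ is
$T_a=\bigcup_{t\leq\tout(a)}a(t)$.

Our data structure has a clock, and supports three operations.
\textsc{Insert}$(a)$ and \textsc{Delete}$(a)$ take effect at the current
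time. \textsc{Advance}$(t)$ moves the clock to the first later time at
which a collision occurs, or to $t\leq\infty$ if this comes first. It
returns the new time, and the set of all objects that collide at that time.
Each operation may depend on the previous answers. We are given an upper
bound $n$ on the number of insertions.

A sequence of operations is \emph{monotone} if we can associate with each
object $a$ an elementary set $D_a\subset\R^2$, called its \emph{domain},
and a set $E_a$ of $O(1)$ \emph{terminal points}, such that:
\begin{itemize}
\item[(M1)] We have $a(t)\subset D_a$ for all $t<\tout(a)$, and
$T_a\subset D_a\cup E_a$.
\item[(M2)] Any two domains are disjoint or equal. A nonempty domain is
shared by $O(1)$ objects, no two of which are alive at the same time.
\end{itemize}
The algorithm does not know the domains or the terminal points, but only
the constants that bound their complexity. At any time, a point lies in the
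domain of at most one alive object, so (M1) implies the following property.
\begin{itemize}
\item[($*$)] Among the objects that are alive at time $t$ and have
contained a point $p$ at some time $t'\leq t$, all but at most one satisfy
$\tout(b)=t$ and $p\in b(t)\cap E_b$.
\end{itemize}
In particular, whenever two objects collide, one of them is deleted at that
time.

As objects need not be closed, something may first happen just after a time
$t$. So we introduce a symbol $t^+$, which is larger than $t$ and smaller
than every real number above $t$. A \emph{moment} is a real number $t$, a
symbol $t^+$, or $\infty$. The \emph{first moment} of a set of times with
infimum $t$ is $t$ if the set contains $t$, and $t^+$ otherwise. The first
moment of the empty set is $\infty$. For a set $Z\subset\R^2$, we denote by
$\tau(b,Z)$ the first moment of $\{t\mid b(t)\cap Z\neq\emptyset\}$. This
definition ignores the deletion of $b$.

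\section{Algorithm for Detecting Collisions}\label{sec:main}

This section describes our data structure, proves that it is correct, and
bounds its running time on a monotone sequence of operations. We use the
parameters
\[
\kappa=\lceil\log^{1/3}n\rceil,\qquad K=2^{\kappa},\qquad r=2^{\kappa^2},
\]
where logarithms are in base 2. We assume that $n$ is large enough, so that
$K$ exceeds any fixed power of $\log n$, and $n$ exceeds any fixed power
of $r$.

\subsection{Algorithm description}\label{sec:algorithm}

The data structure is a tree. Each node holds two sets of objects, called
its \emph{sides}, and is responsible for the collisions between objects on
opposite sides. Each side has a \emph{capacity}, which is a power of 2 that
bounds its size at all times. Both sides of the root contain all the
current objects, and have capacity $2^{\lceil\log n\rceil}$. Any other node
is created empty, and receives insertions and deletions from its parent.
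These updates are carried out immediately and recursively. An object is
\emph{present} on a side if it has been inserted there and not yet removed.

The nodes schedule \emph{events} in a common priority queue, ordered by
moment, then by depth of the node, and then by the indices of the objects
involved. An event is canceled when its node, or one of its objects, is
removed. A node may \emph{report} objects. The operation
\textsc{Advance}$(t)$ processes the events in order. It stops when it has
finished a moment at which some object was reported, or when no event
remains up to time $t$. Reports made at the time where the clock last
stopped are ignored. Note that at a moment $t^+$, every present object $a$
satisfies $\tout(a)>t$.

From now on we consider a single node. We denote by $B$ the side with the
larger capacity $m$, and by $A$ the other side, with capacity
$\alpha\leq m$.

If $m\leq r^2$, the node is a leaf. Whenever two distinct objects become
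present on opposite sides, it schedules an event at the first moment, from
the current one on, at which they intersect. This event reports both
objects.

Otherwise, we set $h=m/r$, and we divide the life of the node into
\emph{epochs}. An epoch ends when the node has received $m/K$ insertions,
counting both sides. The objects present in $B$ at the beginning of an epoch
are \emph{old}, and those inserted into $B$ during the epoch are
\emph{young}. The first epoch has no old objects. In each later epoch, we
build the two auxiliary structures below from scratch.

\paragraph{Containers.}
We fix a formula whose instances are subsets of the plane, called
\emph{zones}. It is chosen general enough to define all the sets in
Lemma~\ref{lem:zones} below, which is a condition that depends only on the
constants in the definition of monotonicity. Each point $p$ is a zone
$\{p\}$, which we always represent by the parameter vector
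$(p,0,\dots,0)$. The following lemma is proved in
Section~\ref{sec:containers}.

\begin{lemma}\label{lem:containers}
In time $m\,r^{O(1)}$, and with failure probability at most $n^{-6}$, we can
partition the parameter space of zones into $r^{O(1)}$ elementary
\emph{classes}, and compute the following for each class $\sigma$: a chain
of \emph{containers} $C_{\sigma,1}\subset\dots\subset C_{\sigma,J}$, where
$J\leq r+1$ and $C_{\sigma,J}$ is the set of all old objects, and old
objects $s_{\sigma,1},\dots,s_{\sigma,J-1}$. Let
$\delta_{\sigma,j}(Z)=\tau(s_{\sigma,j},Z)$ for $j<J$, and
$\delta_{\sigma,J}(Z)=\infty$. Then for all $j$ and all $Z\in\sigma$:
\begin{itemize}
\item[(a)] $|C_{\sigma,j}\setminus C_{\sigma,j-1}|\leq 2h$, where
$C_{\sigma,0}=\emptyset$.
\item[(b)] Every old object $b$ with $\tau(b,Z)<\delta_{\sigma,j}(Z)$ is in
$C_{\sigma,j}$.
\item[(c)] All but at most $h$ objects $b\in C_{\sigma,j}$ satisfy
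$\tau(b,Z)\leq\delta_{\sigma,j}(Z)$.
\end{itemize}
Failure is always detected.
\end{lemma}

We call $\delta_{\sigma,j}(Z)$ a \emph{deadline}. With each container we
associate the elementary \emph{region}
\[
U_{\sigma,j}=\{(p,t)\mid p\in Z\text{ and }t<\delta_{\sigma,j}(Z)
\text{ for some }Z\in\sigma\}.
\]
If $p\in b(t)\cap Z$, then $\tau(b,Z)\leq t$. So by (b),
\begin{equation}\label{eq:safe}
\text{every old object that intersects $U_{\sigma,j}$ is in
$C_{\sigma,j}$.}
\end{equation}
The \emph{level} of $\sigma$ is the largest $j$ such that at most $4h$
objects of $C_{\sigma,j}$ are still present in $B$. It exists by (a), and
it can only increase during the epoch. We denote by $C_\sigma$, $U_\sigma$
and $\delta_\sigma$ the container, region and deadline at the current
level. We also define $V_\sigma=\{(p,t)\mid\{p\}\in\sigma\}$. The sets
$V_\sigma$ partition $\R^3$.

\paragraph{Connections.}
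A \emph{connection} is a pair $(a,\sigma)$ formed by an object of $A$ and a
class. A \emph{request} is a pair $(a,S)$, where $S$ is a set of classes.
It is \emph{served} by any connection $(a,\sigma)$ with $\sigma\in S$.
Connections last until the end of the epoch, and a class is \emph{opened}
when it gets its first connection. We choose the connections using the
following lemma, which is proved in Section~\ref{sec:connections}.

\begin{lemma}\label{lem:connections}
There is a randomized online algorithm with the following guarantee.
Consider a sequence of $m\,r^{O(1)}$ requests, independent of its random
choices, that involves at most $2m$ objects and $r^{O(1)}$ classes. Suppose
that these requests can all be served by $O(m\log n)$ connections to
$O(r\log n)$ classes. Then the algorithm takes $m\,r^{O(1)}$ time, and with
probability at least $1-n^{-6}$, it serves each request on arrival, makes
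at most $Km$ connections, and opens at most $Kr/4$ classes.
\end{lemma}

\paragraph{Children.}
An old object may appear in many containers, for instance if it would cross
many zones after its deletion. Such an object will be marked as
\emph{wild}, and treated separately. The node has three types of children.
\begin{itemize}
\item The \emph{young child} has capacities $\alpha$ and $m/K$. Its sides
are $A$ and the set of present young objects. It lasts as long as the node.
\item The \emph{wild child} has capacities $\alpha$ and $m/K$. Its sides
are $A$ and the set of present wild objects. After every $K$th epoch, we
erase all the wild marks, and we replace this child with a new one.
\item Each open class $\sigma$ has a \emph{class child} with capacities
$\alpha$ and $4h$, which is destroyed at the end of the epoch. Its first
side consists of the present objects that are connected to $\sigma$. When
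$\sigma$ is opened, and whenever its level increases, we add to the second
side each present object of $C_\sigma$ that is neither wild nor already
there.
\end{itemize}
An old object becomes wild as soon as it has been inserted into $K^3$ class
children during the current epoch. It remains in these children. When an
object is removed from a side of the node, we first remove the
corresponding copies from the children, and then we update the levels.

\paragraph{Events.}
In each epoch except the first, we do the following for each $a\in A$,
either at the beginning of the epoch, or when $a$ is inserted. Let $t_0$ or
$t_0^+$ be the current moment. We compute a cylindrical decomposition of
$\R^3$, with time as its first axis, for the object $a$, the plane $t=t_0$,
and all the sets $U_{\sigma,j}$ and $V_\sigma$. It splits the time axis
into points and open intervals, called \emph{periods}, and the current
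moment is the first moment of one of them. We \emph{examine} $a$
immediately, and we schedule an examination at the first moment of each
later period. Pending examinations are canceled at the end of the epoch.

To examine $a$, we go through the cells $\xi\subset a$ that project onto
the current period. Let $S(\xi)$ be the set of classes $\sigma$ such that
$\xi\subset U_\sigma$, and let $\sigma(\xi)$ be the class such that
$\xi\subset V_{\sigma(\xi)}$. There are two cases.
\begin{itemize}
\item[(1)] If $\sigma(\xi)\in S(\xi)$, we issue the request $(a,S(\xi))$,
and we update the class children according to the new connections.
\item[(2)] Otherwise, we say that $\xi$ is \emph{crowded}. We will see that
$\xi$ is then a single point $(p,t)$, where many objects collide. We report
$a$. If this point has not been found crowded earlier in the epoch, we also
scan the present old objects, and we report those that contain it.
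\end{itemize}

The epoch \emph{fails} if the construction of Lemma~\ref{lem:containers}
fails, if a request is not served, or if one of the bounds $Km$ and $Kr/4$
of Lemma~\ref{lem:connections} is about to be exceeded. In this case we
discard the whole tree, and we resume at the current moment with a single
leaf that holds all the objects on both sides. The rest of the sequence
then takes $O(n^2\log n)$ time.

\subsection{Proof of correctness}\label{sec:correctness}

We first show that a deadline cannot pass until many objects have entered
the zone.

\begin{lemma}\label{lem:deadline}
If $Z\in\sigma$ and $\delta_\sigma(Z)<\infty$, then more than $h$ present
old objects $b$ satisfy $\tau(b,Z)\leq\delta_\sigma(Z)$.
\end{lemma}
\begin{proof}
The level $j$ of $\sigma$ is less than $J$, so $C_{\sigma,j+1}$ has more
than $4h$ present objects. By Lemma~\ref{lem:containers}(a), $C_{\sigma,j}$
has more than $2h$ of them, and we conclude by
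Lemma~\ref{lem:containers}(c).
\end{proof}

\begin{lemma}\label{lem:crowded}
If a cell $\xi$ is found crowded, then the current moment is a real number
$t$, the cell is a single point $(p,t)$, and at least $h$ present old
objects $b$ satisfy $\tout(b)=t$ and $p\in b(t)\cap E_b$.
\end{lemma}
\begin{proof}
If the current moment is $t$, let $t'=t$. If it is $t^+$, pick $t'>t$ in
the current period, such that $t'<\tout(b)$ for every present object $b$.
Let $(p,t')$ be any point of $\xi$ at time $t'$, and let
$\sigma=\sigma(\xi)$. As $U_\sigma$ is a union of cells, it does not contain
$(p,t')$. Since $\{p\}\in\sigma$, it follows that
$\delta_\sigma(\{p\})\leq t'$. By Lemma~\ref{lem:deadline}, more than $h$
present old objects have contained $p$ by time $t'$. They are alive at time
$t'$, so by ($*$), at least $h$ of them satisfy $\tout(b)=t'$ and
$p\in b(t')\cap E_b$.

This rules out the moment $t^+$. So the period is $\{t\}$, and every point
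of $\xi$ lies above a terminal point. Thus $\xi$ is finite, and as it is
connected, it is a single point.
\end{proof}

\begin{lemma}\label{lem:capacity}
No capacity is exceeded, and no object is inserted twice into the same side
of a node.
\end{lemma}
\begin{proof}
Both claims hold at the root. Suppose that they hold at a node. The second
claim for its children follows directly from the rules above. As for the
first, the sides taken from $A$ have size at most $\alpha$, there are at
most $m/K$ young objects, and $C_\sigma$ has at most $4h$ present objects.

It remains to count the present wild objects. At any time, the class
children together hold at most $(Kr/4)\cdot 4h=Km$ copies of old objects.
A present object that became wild during the current epoch accounts for
$K^3$ of them. So at most $m/K^2$ such objects are present at any time
during this epoch, or afterwards. The marks are erased every $K$ epochs,
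and hence at most $m/K$ wild objects are present.
\end{proof}

We can now show that \textsc{Advance} gives the right answer. Every
reported object is involved in a collision: This is clear at a leaf, and in
Case (2) it follows from Lemma~\ref{lem:crowded}, as $h\geq 2$.

Conversely, suppose that \textsc{Advance} has processed all the events up
to and including a time $t$, which is later than the time where it started.
Suppose that two distinct objects $a\in A$ and $b\in B$ of some node
contain a common point $(p,t)$. We prove that they have both been reported
at time $t$, by induction on the product of the capacities of this node.

At a leaf, the event of this pair cannot be earlier than $t$, because by
($*$) one of the two objects would have been deleted. So it is at time $t$.
At an internal node, if $b$ is young or wild, then $a$ and $b$ are on
opposite sides of the young child or the wild child, and the induction
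hypothesis applies.

So assume that $b$ is old and not wild. Let $\xi$ be the cell of the
decomposition for $a$ that contains $(p,t)$. This cell has been examined
during the current epoch. If it was crowded, then $\xi=\{(p,t)\}$, and both
objects were reported at time $t$ in Case (2). Otherwise, $a$ is connected
to a class $\sigma$ such that $\xi\subset U_{\sigma,j}$, where $j$ was the
level of $\sigma$ during this examination. By~\eqref{eq:safe}, we have
$b\in C_{\sigma,j}\subset C_\sigma$. So $a$ and $b$ are on opposite sides
of the class child of $\sigma$, and the induction hypothesis applies again.

\subsection{Analysis}\label{sec:analysis}

The rest of this section is devoted to the proof of our main theorem.

\begin{theorem}\label{th:main}
Any monotone sequence of $O(n)$ operations \textsc{Insert},
\textsc{Delete} and \textsc{Advance} can be executed online in
$n\,2^{O(\log^{2/3}n)}$ expected time.
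\end{theorem}

We need to show that the requests of an epoch can be served cheaply. We
begin with the zones that we would have chosen if we had known the future.

\begin{lemma}\label{lem:zones}
For any set of at most $3m$ objects of a monotone sequence, there is a
partition $\mathcal Z$ of the plane into $O(r\log n)$ elementary sets, each
of which is a single point or meets the traces of at most $h$ of these
objects. The number of pairs $(a,Z)$ such that $Z\in\mathcal Z$ meets $T_a$
is $O(m\log n)$.
\end{lemma}
\begin{proof}
We cut each distinct domain into the $O(1)$ cells given by its own
cylindrical decomposition. We obtain $O(m)$ disjoint \emph{pieces}. By
continuity, two pieces appear in the same order along every vertical line
that meets both.

Take a sample of $O(r\log n)$ pieces, add two dummy pieces at
$y=\pm\infty$, and sweep a vertical line across the plane. The sorted list
of sample pieces that it meets changes only at the ends of their
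projections, and each piece that enters or leaves the list creates $O(1)$
new adjacent pairs. For each pair, and each maximal interval over which it
is adjacent, the points lying between the two pieces form a \emph{gap}. The
gaps and the sample pieces partition the plane into $O(r\log n)$ elementary
sets. A gap meets no sample piece. So if the sample is an $\eps$-net, where
$\eps$ is a small enough multiple of $1/r$, then each gap meets the domains
of at most $h/2$ objects. The same is true of a sample piece, which meets
only one domain.

We now refine this partition. Within each set, we sort the terminal points
lexicographically, with multiplicity, and we select every $(h/2)$th one. We
cut the set into the selected points, and the open lexicographic intervals
that they delimit. This adds $O(r)$ elementary sets, and each interval
contains fewer than $h/2$ terminal points. As $T_a\subset D_a\cup E_a$, the
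first claim follows.

A single point $p$ lies in the domains of $O(1)$ objects, and any other
trace containing $p$ has it as a terminal point. So the number of pairs is
$O(hr\log n+m)=O(m\log n)$.
\end{proof}

\begin{lemma}\label{lem:hindsight}
The requests of an epoch can all be served by $O(m\log n)$ connections to
$O(r\log n)$ classes.
\end{lemma}
\begin{proof}
At most $2m$ objects are present in $A$ during the epoch, and there are at
most $m$ old objects. Let $\mathcal Z$ be the partition given by
Lemma~\ref{lem:zones} for all these objects, and let $\sigma_Z$ denote the
class of a zone $Z$. We connect $a$ to $\sigma_Z$ for each
$Z\in\mathcal Z$ that meets $T_a$. The numbers of connections and classes
are as claimed.

Consider a request $(a,S(\xi))$ issued at a moment $\mu$. For every
$Z\in\mathcal Z$ that is not a single point, we have
\begin{equation}\label{eq:deadline}
\delta_{\sigma_Z}(Z)>\mu.
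\end{equation}
Indeed, otherwise Lemma~\ref{lem:deadline} gives more than $h$ old objects
$b$ that are present at moment $\mu$ and satisfy $\tau(b,Z)\leq\mu$. They
reach $Z$ no later than their deletion, so their traces meet $Z$, which
contradicts Lemma~\ref{lem:zones}.

If $\mu=t$, let $t'=t$. If $\mu=t^+$, pick $t'>t$ in the current period,
smaller than $\tout(a)$ and than the finitely many deadlines
in~\eqref{eq:deadline}. Let $(p,t')$ be a point of $\xi$, and let $Z$ be
the zone of $\mathcal Z$ that contains $p$. As $p\in T_a$, the object $a$
is connected to $\sigma_Z$. If $Z=\{p\}$, then $\sigma_Z=\sigma(\xi)$,
which is in $S(\xi)$ because we are in Case (1). Otherwise
$t'<\delta_{\sigma_Z}(Z)$, so $U_{\sigma_Z}$ contains $(p,t')$, and thus
the whole cell $\xi$. In both cases $\sigma_Z\in S(\xi)$, and the request
is served.
\end{proof}

\begin{lemma}\label{lem:work}
The total time spent by the tree before any failure is
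$n\,2^{O(\kappa^2)}$.
\end{lemma}
\begin{proof}
Consider a node that receives $I$ insertions. We charge the removal of an
object, an event or a node to its creation, and we charge $O(\log n)\leq r$
for each operation on the queue. A leaf takes $I\,r^{O(1)}$ time.

An internal node has at most $IK/m$ epochs after the first one. In each of
them, the decompositions have $m\,r^{O(1)}$ cells in total, and each cell is
examined at most once. The containers, the levels and the connections are
maintained in $m\,r^{O(1)}$ time, by Lemmas~\ref{lem:containers},
\ref{lem:connections} and~\ref{lem:hindsight}. The old objects have $O(m)$
terminal points, so by Lemma~\ref{lem:crowded} there are $O(m/h)=O(r)$
distinct crowded points, each causing one scan. Thus, for some
$Q=r^{O(1)}$, every node takes time at most $QI$, excluding its
descendants.

The young child receives at most $I$ insertions. The wild child is replaced
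at most $I/m$ times. Each wild child only receives objects that were
present at its creation, or that are inserted into the node during its
life. The former are at most $2m$, and there are none for the first wild
child. So the wild children receive at most $3I$ insertions. The class
children receive at most $Km+K^3m$ insertions per epoch, and hence at most
$2K^4I$ in total.

Let $f(w)$ be the worst-case time per insertion for a node and all its
descendants, when the product of its capacities is $2^w$. As $4h=4m/r$, the
bounds above give
\[
f(w)\leq Q+4f(w-\kappa)+2K^4f(w-\kappa^2+2),
\]
where $f(w)=0$ for $w<0$. For $\kappa\geq 6$, we have
\[
4\cdot 2^{-5}+2K^4\cdot 2^{-5\kappa+10/\kappa}
=\tfrac18+2^{1-\kappa+10/\kappa}\leq\tfrac12,
\]
so $f(w)\leq 2Q\cdot 2^{5w/\kappa}$ by induction. At the root
$w\leq 2\kappa^3$, and thus $f(w)=2^{O(\kappa^2)}$.
\end{proof}

It remains to bound the probability of a failure. As the answers are always
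correct, the sequence of operations does not depend on our random choices.
For the sake of analysis, imagine that we run the tree on this fixed
sequence, and that a failure only halts the node where it occurs, together
with its descendants. The proof of Lemma~\ref{lem:work} still applies, so
there are at most $n^2$ epochs in the whole tree.

The updates received by a node depend only on the random choices of its
ancestors. Once these choices and the containers of an epoch are fixed, so
are its levels, its examinations and its requests. In particular, the
requests do not depend on the connections that we make, or on the wild
marks. So Lemma~\ref{lem:connections} applies, and each epoch fails with
conditional probability at most $2n^{-6}$. The probability of any failure is
therefore at most $2n^{-4}$, and the expected cost of the
$O(n^2\log n)$-time fallback is negligible. This completes the proof of
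Theorem~\ref{th:main}.

\section{Auxiliary Data Structures}

We now construct the two structures that were used in
Section~\ref{sec:algorithm}. Neither construction relies on monotonicity.

\subsection{Containers}\label{sec:containers}

In this section, we prove Lemma~\ref{lem:containers}. Each zone $Z$ defines
a total order $\prec_Z$ on the old objects: We sort them by $\tau(b,Z)$,
and we break ties by index. If we regard the index as one more parameter of
an object, then the relation $b\prec_Z b'$ is expressed by a formula of
constant size.

We draw a sample $R$ of $O(r^2\log n)$ old objects. With probability at
least $1-n^{-6}$, it meets each set of one of the two types below that has
more than $m/r^2=h/r$ old objects. The classes are the cells of a
cylindrical decomposition of the parameter space for the sets
$\{Z\mid s\prec_Z s'\}$, where $s,s'\in R$. So there are $r^{O(1)}$
elementary classes, and all the zones of a class order $R$ in the same way.

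Consider a class $\sigma$, and pick a zone $Z_0\in\sigma$. We sort the old
objects according to $\prec_{Z_0}$, and we cut this list into $J-1\leq r$
blocks of $h$ objects, followed by a remainder of fewer than $h$ objects.
The intervals of an order $\prec_Z$ are our first type of sets, so the
$j$th block contains an object $s_{\sigma,j}\in R$. Let $L_j$ be the set of
objects that precede $s_{\sigma,j}$ in the list, and let $L_J$ be the whole
list. Then $|L_1|\leq h$ and $|L_j\setminus L_{j-1}|\leq 2h$.

Our second type of sets is
\[
Y_j=\{b\mid b\prec_Z s_{\sigma,j}\text{ for some, but not all, zones }
Z\in\sigma\}.
\]
As $\sigma$ is elementary, $Y_j$ is defined by a formula of constant size.
(Its parameters depend on $R$, but the $\eps$-net property holds for all
parameters simultaneously.) It contains no object of $R$, because the order
of $R$ is constant over $\sigma$. So $|Y_j|\leq h/r$, and the set
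$Y=Y_1\cup\dots\cup Y_{J-1}$ has at most $h$ objects. We define
\[
C_{\sigma,j}=L_j\cup Y.
\]

Property (a) follows from the bounds above. Properties (b) and (c) are
trivial when $j=J$, so let $j<J$ and $Z\in\sigma$. An object $b\notin Y$
is in $L_j$ if and only if $b\prec_Z s_{\sigma,j}$. This relation holds
when $\tau(b,Z)<\delta_{\sigma,j}(Z)$, which gives (b). It implies that
$\tau(b,Z)\leq\delta_{\sigma,j}(Z)$, which gives (c).

Each comparison, and each test for membership in $Y_j$, takes constant
time, so the construction takes $m\,r^{O(1)}$ time. We declare a failure if
a block contains no object of $R$, or if $|Y|>h$ for some class.

\subsection{Connections}\label{sec:connections}

We now prove Lemma~\ref{lem:connections}. This is an online facility
location problem, where a connection costs 1 and opening a class costs $h$.
Following Alon et al.~\cite{Alon}, we maintain a fractional solution by
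multiplicative updates, and we round it with random thresholds.

\paragraph{Fractional solution.}
Let $N$ be the number of classes. We keep a variable $u_{a\sigma}$ for each
object and each class, and a variable $v_\sigma$ for each class. They all
start at $1/N$. We write $g_{a\sigma}=\min(u_{a\sigma},v_\sigma)$. When a
request $(a,S)$ arrives, we repeat the following \emph{round} as long as
$\sum_{\sigma\in S}g_{a\sigma}<1$: For each $\sigma\in S$, we double
$u_{a\sigma}$ if $u_{a\sigma}\leq v_\sigma$, and otherwise we multiply
$v_\sigma$ by $1+1/h$.

Let $\Phi=\sum_{a,\sigma}u_{a\sigma}+h\sum_\sigma v_\sigma$. Initially
$\Phi\leq 2m+h$, and each round increases $\Phi$ by
$\sum_{\sigma\in S}g_{a\sigma}<1$. The solution whose existence is assumed
in the lemma has a connection $(a,\sigma)$ with $\sigma\in S$. The round
increases one of the two variables $u_{a\sigma}$ and $v_\sigma$ of this
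connection, and that variable was less than 1. This can happen at most
$\lceil\log N\rceil$ times to $u_{a\sigma}$, and at most
$h\lceil\log N\rceil$ times to $v_\sigma$. So the number of rounds is
$O((m\log n+hr\log n)\log N)=O(m\log^2n)$. It follows that the running time
is $m\,r^{O(1)}$, and that $\Phi=O(m\log^2n)$ at the end.

\paragraph{Rounding.}
Let $\lambda=9\ln n$. At the beginning, each class draws an independent
threshold $\theta_\sigma$, uniformly in $[0,1/\lambda]$. After the rounds
of a request $(a,S)$, we connect $a$ to every $\sigma\in S$ such that
$g_{a\sigma}\geq\theta_\sigma$. The fractional solution does not depend on
the thresholds, so this request remains unserved with probability at most
\[
\prod_{\sigma\in S}\max(0,1-\lambda g_{a\sigma})\leq e^{-\lambda}=n^{-9}.
\]
As there are at most $n^2$ requests, they are all served with probability
at least $1-n^{-7}$.

Now consider the final values of the variables. An open class satisfies
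$v_\sigma\geq\theta_\sigma$. The number of such classes is a sum of
independent indicators, whose mean is at most
$\lambda\Phi/h=O(r\log^3n)$. A connection satisfies
$u_{a\sigma}\geq\theta_\sigma$. The number of such pairs is a sum, over the
classes, of independent variables with values in $[0,2m]$, and its mean is
at most $\lambda\Phi=O(m\log^3n)$. By the Chernoff--Hoeffding bound, these
two numbers are $O(r\log^3n)$ and $O(m\log^3n)$, except with probability
$2^{-\Omega(\log^3n)}$. So they are at most $Kr/4$ and $Km$, as required.

\section{Application to Weighted Straight Skeletons}\label{sec:skeleton}

In this section, we apply Theorem~\ref{th:main} to the wavefront of a
weighted polygon. We then consider curved motorcycle graphs, and weights of
both signs.

\subsection{Preliminaries}\label{sec:prelss}

Let $P$ be a polygon with $n$ vertices, possibly with holes, and with
positive edge weights. The wavefront at time $t$ bounds an open region
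$P(t)$, where $P(0)$ is the interior of $P$. The line supporting each
wavefront edge moves inward at a speed equal to its weight, and each vertex
follows the intersection of the lines of its two edges. The \emph{features}
of the wavefront are its vertices and its relatively open edges.

A \emph{wavefront event} occurs when a vertex meets another feature. The
place where it happens is a \emph{contact point}. There may be several
contact points at the same time, each involving any number of features. The
wavefront is then updated as follows. Edges of length zero disappear. Where
two edges overlap, their common part leaves the wavefront. Near each
contact point, the remaining region is a union of disjoint wedges, and each
wedge receives a new vertex between its two sides. In general position,
these are the usual edge events and split events.

Vertices of angle $\pi$ require a convention~\cite{Biedl}. If the two edges
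of such a vertex have the same weight, it moves orthogonally to them.
Otherwise, we remove it, and one of its edges absorbs the other and imposes
its weight. The endpoints of the merged edge are regarded as new vertices.
Our result holds for any fixed constant-time rule for choosing the
absorbing edge.

The arcs of the weighted straight skeleton are the segments traced by the
vertices, the overlaps, and the absorbed edges. We regard an edge as a new
feature whenever one of its endpoints is replaced. The following properties
are essentially known~\cite{Biedl,EE}; we give a proof that covers
degenerate events. At the time of an event, the statement refers to the
wavefront before the update.

\begin{lemma}\label{lem:wavefront}
The wavefronts at two different times are disjoint. Two open edges can only
meet if they move in opposite directions. The total number of features is
$O(n)$.
\end{lemma}
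\begin{proof}
Between events, $P(t)$ is locally a half-plane, the intersection of two
half-planes, or the union of two half-planes. The same is true of each
wedge after an update. As the weights are positive, each of these
half-planes moves strictly into itself. So $P(t)$ decreases, and for $t'>t$
the wavefront at time $t'$ lies in $P(t)$. This proves the first claim.

If two open edges crossed transversally, they would have crossed slightly
earlier. If they overlapped while moving in the same direction, they would
both have swept the points just behind the overlap, shortly before. This is
impossible, since wavefronts at different times are disjoint, and features
are disjoint between events. This proves the second claim.

Let $\Theta$ be the sum of the interior angles at the vertices of the
wavefront. It is nonnegative, it is constant between events, and it is
initially less than $2\pi n$. Consider a contact point $p$ that is reached
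by $k\geq1$ vertices at time $t$. Take a small disk $\Delta$ centered at
$p$, and a time $t'$ just before $t$. The line of any edge that meets
$\Delta$ reaches $p$ at time $t$, so at time $t'$ it has $p$ strictly on
its inner side. Hence $P(t')\cap\Delta$ is star-shaped around $p$. Its
boundary has $k$ wavefront vertices, with angles $\phi_1,\dots,\phi_k$, and
$d\geq 0$ circular arcs, whose angles tend to
$\omega_1,\dots,\omega_d\geq0$ as $t'\to t$. In the limit, the boundary
turns by $\pi/2$ at each end of an arc, and it turns by $2\pi$ in total. So
$\sum_i(\pi-\phi_i)+\sum_j(\omega_j+\pi)=2\pi$, that is,
\[
\sum_i\phi_i-\sum_j\omega_j=\pi(k+d-2).
\]
The angles of the wedges at $p$ are the positive values $\omega_j$, so this
is the amount by which $\Theta$ decreases at $p$. We have $k+d\geq3$,
because $d=0$ implies $k\geq 3$, and $k=d=1$ describes a vertex that meets
nothing. So $\Theta$ decreases by at least $\pi(k+d)/3$, while $O(d)$
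features are created at $p$. Finally, each absorption decreases $\Theta$ by
$\pi$, and creates $O(1)$ features. The third claim follows.
\end{proof}

\subsection{Positive weights}

Each feature, with the motion that it has at its creation, is an elementary
subset of $\R^2\times\R$. We insert it when it is created, and we delete it
when it is destroyed. This sequence is not quite monotone, because two
edges that move in opposite directions may end on a common segment.

So we divide the edges into two groups, according to whether the angle of
their inward normal is in $[0,\pi)$ or in $[\pi,2\pi)$. We place two
disjoint translated copies of $P$ in the plane. In the first copy we
simulate all the vertices and the first group of edges, and in the second
copy we simulate all the vertices and the second group. By
Lemma~\ref{lem:wavefront}, no two edges collide. On the other hand, every
contact between a vertex and another feature is a collision in at least one
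copy.

The resulting sequence is monotone. The domain of an edge is its trace, and
it has no terminal point. The domain of a vertex is the open segment that
it traces, and its terminal point is its last position. Condition (M1)
clearly holds. Suppose that a point lies in the domains of two objects. By
Lemma~\ref{lem:wavefront}, they contain it at the same time, so they
collide there, and one of them is a vertex. But a vertex is destroyed when
it collides, so this point is its terminal point, which is not in its
domain. Thus the domains are pairwise disjoint, and (M2) holds.

We call \textsc{Advance}$(\infty)$ until the wavefront is empty. Each call
returns the time of the next wavefront event, and all the features that
contain a contact point. Together with the edges incident to the reported
vertices, they form a set of $k$ features, all of which are destroyed by
this event. We find the contact points by sorting the reported vertices.
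We locate them on the reported edges by plane sweep, and we cut these edges
accordingly. As each overlap ends at contact points, it now consists of
pairs of identical segments, which we remove. We obtain the wedges by
sorting the remaining segments around each contact point. All this takes
$O(k\log k)$ time, and each absorption takes constant time.

By Lemma~\ref{lem:wavefront}, we perform $O(n)$ operations on our data
structure, and the rest of the computation takes $O(n\log n)$ time. So
Theorem~\ref{th:main} yields our main application.

\begin{theorem}\label{th:skeleton}
Let $P$ be a polygon with $n$ vertices, any number of holes, and positive
edge weights. The weighted straight skeleton of $P$ can be computed in
$n\,2^{O(\log^{2/3}n)}$ expected time, without any general position
assumption.
\end{theorem}

\subsection{Curved motorcycle graphs}

Suppose that motorcycle $i$ is launched at time $t_i$, and that its position
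at time $t\geq t_i$ is $p_i(t)$, where $p_i$ is continuous and injective,
and has an elementary graph. It crashes when it reaches the track of another
motorcycle. Launches may be decided during the simulation, for instance in
response to a crash. For simplicity, we assume that no two crashes are
simultaneous, and that no motorcycle runs into the starting point of
another one.

We represent motorcycle $i$ by the growing object
$a(t)=\{p_i(t')\mid t_i<t'\leq t\}$. When two objects collide, we find in
constant time which motorcycle has crashed. If it is motorcycle $i$, at time
$t$, we replace its object with the stationary object
$\{p_i(t')\mid t_i<t'<t\}$. This set serves as the domain of both objects,
and the crashing point is a terminal point. The domain of a motorcycle that
never crashes is its trace. So the sequence is monotone.

\begin{corollary}\label{cor:curved}
The motorcycle graph of $n$ motorcycles with semi-algebraic motions as
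above can be computed in $n\,2^{O(\log^{2/3}n)}$ expected time.
\end{corollary}

\subsection{Weights of both signs}

An edge with a negative weight moves outward~\cite{Biedl}, so a point may
be swept several times. The reduction below shows that extending
Theorem~\ref{th:skeleton} to this case would give an almost linear-time
algorithm for Hopcroft's problem on integer input. It is similar in spirit
to the reductions by Erickson~\cite{Er95} from Hopcroft's problem to
problems on lines in space.

\begin{proposition}\label{prop:signs}
Suppose that we are given $n$ distinct points $(x,y)$ and $n$ distinct
lines $y=ax+b$, where $x,y,a,b$ are integers. Deciding whether a point lies
on a line reduces, in $O(n)$ time, to finding the first wavefront event of
a polygon with $O(n)$ vertices and nonzero weights.
\end{proposition}
\begin{proof}
With each input point and each input line, we associate a moving point,
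respectively
\[
p(t)=(2x+t,\;4y-4x^2+2xt)\qquad\text{and}\qquad
q(t)=(a+2t,\;4b+a^2+at).
\]
Two moving points of the same type are always at distance at least 1.
Writing $u=t-(2x-a)$, we have
\[
p(t)-q(t)=\bigl(-u,\;4(y-ax-b)+(2x-a)u\bigr).
\]
Let $M$ be an integer larger than all the values $|2x-a|$. If the point
lies on the line, then $p$ and $q$ meet at a time in $(-M,M)$. Otherwise,
they are always at distance at least $1/M$: Either $|u|\geq 1/M$, or the
second coordinate above has absolute value at least 3. In any case, they
are at distance at least 1 at time $-M$.

We start the wavefront at time $-M$. Around each moving point, we place a
triangular hole of diameter less than $1/(3M)$, whose sides are parallel to
$(0,1)$, $(3,1)$ and $(3,2)$. The weight of a side is the inner product of
the velocity of this point with the unit normal pointing out of the hole.
It is nonzero, as the velocities are $(1,2x)$ and $(2,a)$. With these
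weights, each hole is translated together with its point. We enclose the
holes in a square with unit weights, large enough to play no role until
time $M$. Then a wavefront event occurs before time $M$ if and only if some
point lies on some line.
\end{proof}

\end{document}
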